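# Solution of the Master Equation and Upper Critical Dimension for Extremal Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** The master equation of the Bak-Sneppen model on a ring of any size $L$ is reduced exactly to $O(L^3)$ ordinary differential equations. On the infinite lattice, critical avalanches are shown to obey power law bounds in every dimension. Mean field behavior is proved to fail for $d\le4$, and to hold for $d>4$ if the interaction is sufficiently spread out.

PACS numbers: 87.10.+e, 05.40.-a, 05.65.+b

## I. INTRODUCTION

The aim of this article is to solve the master equation of the Bak-Sneppen model [1] for any number of elements, and to derive from the resulting equations the critical behavior of the infinite system.

Each element $v$ of a lattice carries a value $x_v\in[0,1]$. An update selects the element $a$ with the largest value and gives new independent uniform values to the elements of $a+N$. The *rule* $N$ is a bounded random set of $K\ge2$ sites containing $0$, drawn afresh at each update. Its law is invariant under permutations and reflections of the coordinates. There are three main examples:

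- the *standard* rule, where $N$ consists of $0$ and its $2d$ neighbors;
- the *one-neighbor* rule of Balboni [2], where $N$ consists of $0$ and one neighbor chosen at random;
- the *range $\ell$* rule, where $N$ consists of $0$ and $K-1$ other sites chosen uniformly in $[-\ell,\ell]^d$.

The first two are the nearest neighbor (n.n.) rules.

Balboni [2] wrote the master equation for the joint density $p_i(\vec x)$ after $i$ updates as a map on $L!$ functions of $L$ variables. For $L=4$ he reduced it to one function of two variables, and he left the reduction for general $L$ open. Stationary densities were later found for the standard rule with $L=4,5$ [3], and for related models in which an update spares only one or two elements [4].

Large systems are studied through avalanches [5,6]. Put $y_v=-\ln x_v$, so that new values are exponential and the smallest is selected. A *$t$-avalanche* starts with an update at its origin. It continues, always at the smallest of the values it has renewed, until all of these exceed $t$. Its *range* is the set of renewed elements, of size $R$, and its *duration* $T\ge R/K$ is the number of updates. We write $\chi(t)=\mathbb E_tR$ and $S(t)=\mathbb E_tT$. On $\mathbb Z^d$ we put
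$$t_c=\sup\{t:\ \mathbb P_t(T<\infty)=1\},\qquad \epsilon=|t_c-t| .$$

Hénard [7], completing a program of Meester and Znamenski [8], recently proved for the standard rule that $\chi$ is finite below $t_c$ and that $t_c$ is the self organized threshold of the stationary state. For the one-sided model on $\mathbb Z$ he also showed that critical avalanches are finite, with a power law lower bound on their tail [9]. To our knowledge no power law bound on the critical tail has been proved for a symmetric rule. The dimension above which the exponents become those of the random neighbor model [10] has been placed at $8$ [11], $6$ [12] and $4$ [13] by simulations and scaling arguments.

We prove four results. The positive constants $c,C$ may depend on $d$ and on the rule, while *absolute* constants do not. The letter $X$ stands for either $R$ or $T$.

**(A)** For both n.n. rules and every $L$, the stationary density on the ring is given by Eq. (8), and the densities $p_i$ issued from $p_0=1$ by Eq. (7). These formulas involve only the $O(L^3)$ ordinary differential equations (5) and (6).

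**(B)** There is an absolute $\alpha>0$ such that, for every rule and every $d$,
$$c\,n^{-70}\le \mathbb P_{t_c}(X\ge n)\le C\,n^{-\alpha}.\tag{1}$$
In particular critical avalanches are almost surely finite.

**(C)** There are absolute $\lambda_0>0$ and $d_0$ with the following property. For the range $\ell$ rule with $d\ge5$ and $K\le\lambda_0\ell^d$, and for both n.n. rules with $d\ge d_0$,
$$\chi\sim\frac1\epsilon,\qquad S\sim\frac C\epsilon,\qquad \mathbb P_{t_c}(X\ge n)\asymp n^{-1/2},\qquad \mathbb P_{t_c+\epsilon}(T=\infty)\asymp\epsilon.\tag{2}$$
Here $\asymp$ means that the ratio stays between two positive constants. These are the mean field laws.

**(D)** For every rule, as $t\uparrow t_c$,
$$\epsilon S\to\infty\quad(d=4),\qquad S\ge c\,\epsilon^{-(d+6)/(2d+2)}\quad(d\le3).\tag{3}$$

Together (C) and (D) show that the upper critical dimension is four, in the spread-out sense familiar from percolation [14].

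## II. HOW CORRELATIONS BETWEEN ELEMENTS ARE ERASED

The information correlations of [2] arise from knowing which element is extremal. They disappear when we condition on the history of a completed avalanche. This fact underlies the hierarchy of Maslov [6] and was made rigorous in [7,8]. We recall the argument, which is the same for every rule.

Use the same random numbers for all $t$, so that an avalanche is prolonged when $t$ increases. An avalanche with finite range ends almost surely, because if at most $n$ values are below $t$, then $n$ updates producing only values above $t$ terminate it. Its history has used the final values only through the fact that each exceeds $t$. Given the history, these values are therefore independent, each distributed as $t$ plus an exponential variable. In the variables $x$, their density on a subset $D$ of the range is
$$W_t(D)=\prod_{v\in D}e^t\,\mathbf 1\{y_v>t\}.$$

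Now raise $t$. Each element $a$ of the range $A$ is crossed at rate one and starts a new $t$-avalanche, which uses fresh random numbers. We call this a *graft*. Its effect is
$$(A,T)\to(A\cup(a+A'),\,T+T'),\tag{4}$$
where $(A',T')$ is an independent $t$-avalanche with origin $0$. While a graft is in progress, the elements of $A$ that it has not yet touched keep the density $W_t$.

## III. SOLUTION OF THE MASTER EQUATION FOR THE N.N. MODELS

Let $V$ be the ring of $L$ elements and let $0<z\le1$. For an avalanche with origin $o$, define $P_t(o,D)=\mathbb E_t[z^T;\text{ range}=D]$. The forward equation of (4) is
$$\partial_tP_t(o,D)=-|D|\,P_t(o,D)+\sum_{A\cup B=D}\ \sum_{a\in A}P_t(o,A)P_t(a,B),\tag{5}$$
with $P_0(o,D)=z\,\mathbb P(o+N=D)$.

To obtain the joint density we must also describe unfinished avalanches. Consider the event that $n\le T$, that the first $n$ updates have renewed exactly the set $D$, and that the values on $D$ are then $(x_v)_{v\in D}$. Let $F_t(o,D)$ be its density, summed over $n\ge1$ with weight $z^n$.

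The term $n=1$ contributes $P_0(o,D)$. Every later update belongs to exactly one of the grafts (4). Suppose that this graft began at level $s<t$, at an element $a$ of the range $A$, and has so far renewed the set $B$. The past contributes $P_s(o,A)$, the graft contributes $F_s(a,B)$, and the untouched values contribute $W_s(A\setminus B)$. By Sec. II these factors multiply. Integrating over $s$ we find $F_0=P_0$ and
$$\partial_tF_t(o,D)=\sum_{A\cup B=D}\ \sum_{a\in A}P_t(o,A)\,W_t(A\setminus B)\,F_t(a,B).\tag{6}$$
This is a linear system with locally bounded coefficients, in which $\vec x$ is only a parameter. It therefore determines $F$.

The model started from $p_0=1$ is the process (4) started at level $0$ from $(A,T)=(V,0)$. Grafts arrive at rate $L$, so the generating function of the time elapsed at level $t$ is
$$Z_t=\exp\Big[-L\int_0^t\Big(1-\sum_DP_s(0,D)\Big)ds\Big].$$
The same decomposition then gives, for $z<1$,
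$$\sum_{i\ge1}z^ip_i(\vec x)=\int_0^\infty dt\,Z_t\sum_{a,B}F_t(a,B)\,W_t(V\setminus B).\tag{7}$$

For the stationary state take $z=1$ and fix $t>0$. After a finite transient, the evolution is a succession of $t$-avalanches. Seen from their origins they are independent and identically distributed, with finite mean duration $S(t)$. Each has a positive probability of covering $V$, and then leaves the density $W_t(V)$. So the chain regenerates and has a unique stationary law, which must be translation invariant.

Let $f$ be a bounded translation invariant function that vanishes unless all $y_v\le t$. It can be nonzero only when the current avalanche has renewed every element. By the law of large numbers its time average is $S(t)^{-1}\int fF_t(0,V)\,d\vec x$. Averaging over translations, we obtain the stationary density:
$$p_\infty(\vec x)=\frac1{L\,S(t)}\sum_{o\in V}F_t(o,V)\qquad\text{for any }t\ge\max_vy_v.\tag{8}$$
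The normalization is also given by (5), since (4) implies $S'=\chi S$ [6], with $S(0)=1$ and $\chi=\sum_D|D|P_t(0,D)$.

A range is an arc containing its origin. By translation invariance (5) has at most $L(L-1)/2$ unknowns, and (6) has at most $L$ times as many. This proves (A).

Between two consecutive values $y_v$, the coefficients of (6) depend on $\vec x$ only through its ordering. Each of the $L!$ functions of [2] is thus obtained from an ordered product of $L$ propagators, and is a finite sum of products of functions of one variable.

## IV. THE SIMPLEST MODEL AND THE CASE $L=4$

We first check the formulas against known results. In this section $x=e^{-t}$.

Equation (7) also holds for $N=\{0\}$. Then $P=zx/(1-z+zx)$, $F=P/x$ and $Z=(P/z)^L$, and we find
$$p_i=\frac{(L+i-1)!}{L!\,i!}\sum_a\big(1-\max_{v\ne a}x_v\big)^i,$$
in agreement with [2].

For the standard rule with $L=4$, a range is a triple or the whole ring. The triple has $P=q=3/(1+2e^{3t})$ and $F=qe^{3t}$, and $S=e^t/q$. The sum $\Phi=\sum_oF_t(o,V)$ obeys
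$$\Phi'=\chi\Phi+(4-2q)\,qe^{4t}\sum_v\mathbf 1\{y_v>t\}.$$
Hence
$$p_\infty=\frac14\sum_v\int_0^{y_v}(4-2q)q^2e^{3t}dt=\frac32\sum_v\frac{1-x_v^3}{(2+x_v^3)^2},$$
which is the formula of Schlemm [3].

Now take the one-neighbor rule with $L=4$, the case iterated in [2]. Put $q=P_t(0,\{0,1\})$ and $r=P_t(0,\{0,1,2\})$. Equation (5) gives $q=x^2/(1+x^2)$, $P_t(1,\{0,1,2\})=2r$ and
$$r'=4r^2+(7q-3)r+q^2,\qquad r(0)=0.$$
The substitution $4r=-4q-\varphi'/\varphi$ leads to $\varphi''+(q+3)\varphi'+4q\varphi=0$, and the required solution is
$$\varphi=(1+2x^2)\big(\sqrt2+\operatorname{arsinh}x-\operatorname{arsinh}1\big)-x\sqrt{1+x^2}.$$
Moreover $\chi=4-4q-4r=4+\varphi'/\varphi$. All the $y_v$ exceed $t$ exactly once per avalanche, so the stationary law of the maximum is
$$\mathbb P\big(\max_vx_v<x\big)=\frac1S=\frac{2\sqrt2\,x^4}{\varphi}.\tag{9}$$

## V. MASTER EQUATION FOR THE INFINITE LATTICE

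This section adapts known tools to a general rule on $\mathbb Z^d$. For a function $f$ of the range, (4) gives
$$\frac d{dt}\mathbb E_tf(A)=\mathbb E_t\sum_{a\in A}\big[f(A\cup(a+B))-f(A)\big],\tag{10}$$
where $A$ and $B$ are independent ranges with origin $0$.

If $f$ depends only on $R\wedge n=\min(R,n)$, the relevant jump rate is bounded, and (10) holds in integrated form at all levels. Below $t_c$ there are finitely many grafts. Stopping at size $n$ and letting $n\to\infty$ then extends (10) to any $f$ for which the sum has an integrable bound, locally in $t$. The right side is continuous, because a given level almost surely carries no graft.

By (10), $\chi_n=\mathbb E_t(R\wedge n)$ satisfies $\chi_n'\le\chi_n^2$. So $\chi$ stays finite on $[t,t+1/\chi(t))$. This shows that $t_c\ge1/K$, and that $\chi\ge1/\epsilon$ below $t_c$.

Next let $M(t,h)=\mathbb E_t(1-e^{-hR})$. For $t<t_c$ and $h>0$,
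$$\tfrac1{24}M\,\partial_hM\le\partial_tM\le M\,\partial_hM.\tag{11}$$
The upper bound is the analogue of an inequality of Aizenman and Barsky [15]. The lower bound and the idea of its proof are due to Hénard [7], who obtains the constant $1/10$ for the standard rule.

To prove (11), put $\Delta_a=|(a+B)\setminus A|\le|B|$. Then
$$\partial_tM=\mathbb E\,e^{-h|A|}\sum_{a\in A}(1-e^{-h\Delta_a}),$$
which gives the upper bound. Suppose now that $|B|\ge|A|$. In the lexicographic order, at least $j=\lfloor|B|/2\rfloor$ nonzero elements of $B$ have the same sign, say positive. When they are added to the $i$th largest element of $A$, at most $i-1$ of them land in $A$. Thus
$$\sum_a\Delta_a\ge\tfrac12(|A|\wedge j)(j+1)\ge\tfrac1{12}|A||B|.$$
By concavity, $\sum_a(1-e^{-h\Delta_a})\ge|A|(1-e^{-h|B|})/12$. Since $r/(e^{hr}-1)$ decreases in $r$, exchanging $A$ and $B$ shows that the event $|B|\ge|A|$ carries at least half of $\mathbb E\,|A|e^{-h|A|}(1-e^{-h|B|})=M\partial_hM$. This proves (11).

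For $0<m<1$ define $\Lambda(t,m)>0$ by $M(t,m\Lambda)=m$. Then (11) says that $-1\le\partial_t\Lambda\le-1/24$. Hence $t_c$ is finite, $\Lambda$ has a limit $\Lambda_c(m)\ge0$ as $t\uparrow t_c$, and
$$\Lambda_c(m)+\epsilon/24\le\Lambda(t,m)\le\Lambda_c(m)+\epsilon.\tag{12}$$
As $m\to0$ we have $\Lambda\to1/\chi$, so
$$1/\epsilon\le\chi\le24/\epsilon.\tag{13}$$

For $f=(R\wedge n)^p$ the right side of (10) is at most $C_p\chi\,\mathbb Ef$, with $C_2=3$. Similarly (4) gives $(\mathbb E[T\wedge n])'\le\chi\,\mathbb E[T\wedge n]$. So $S$ and all moments of $R$ are finite below $t_c$, and
$$S=\exp\int_0^t\chi\,ds\le(t_c/\epsilon)^{24},\qquad \mathbb E_tR^2\le K^2S^3.\tag{14}$$

Finally we compare two levels, by the entropy method used for percolation in [16]. For $t_c/2\le s<t_c$ and $s\le t\le2t_c$,
$$\mathbb P_t(X\ge n)\le2\,\mathbb P_s(X\ge n)+C(t-s)^2S(s).\tag{15}$$
Indeed, generate each new value from two variables. One is a Bernoulli variable of parameter $1-e^{-t}$, which decides whether the value is below $t$. The other is uniform and gives its conditional quantile. The succession of updates depends only on the order of the values below $t$, so it is the same function of these variables for every $t$.

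The duration is a stopping time, and each update uses $K$ Bernoulli variables. By Wald's identity, the relative entropy of $\mathbb P_s$ with respect to $\mathbb P_t$ up to time $T\wedge j$ is at most $C(t-s)^2S(s)$. Relative entropy dominates the squared Hellinger distance, and hence $(\sqrt{\mathbb P_t(E)}-\sqrt{\mathbb P_s(E)})^2$ for any event $E$ decided by that time. Letting $j\to\infty$ gives (15).

## VI. POWER LAWS AT THE THRESHOLD

We now prove (B). By the Paley-Zygmund inequality, (13) and (14),
$$\mathbb P_{t_c}\big(R\ge1/(2\epsilon)\big)\ge\mathbb P_t(R\ge\chi/2)\ge\frac{\chi^2}{4\,\mathbb E_tR^2}\ge c\,\epsilon^{70}.$$
Since $T\ge R/K$, this is the lower bound in (1).

The upper bound rests on the following property, in which $\delta=96^{-144}$ and $0<\epsilon\le t_c$:
$$\Lambda_c(m)\le\epsilon\quad\Longrightarrow\quad(1+\delta)m<1\ \text{ and }\ \Lambda_c\big((1+\delta)m\big)\le3\epsilon.\tag{16}$$
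To prove it, take $t=t_c-\epsilon$ and $\psi(h)=\partial_hM=\mathbb E_t[Re^{-hR}]$. This function is decreasing and log-convex, and $\psi(0)=\chi$.

By (12), $M(t,2m\epsilon)\ge m$. By (13), $M(t,h_1)\le m/2$ for $h_1=m\epsilon/48$. It follows that $2m\epsilon\,\psi(h_1)\ge m/2$, so $\psi(h_1)\ge\psi(0)/96$. As $3m\epsilon=144h_1$, log-convexity gives
$$\psi(3m\epsilon)\ge\delta\,\psi(0)\ge\delta/\epsilon .$$
Therefore
$$1>M(t,3m\epsilon)\ge m+m\epsilon\,\psi(3m\epsilon)\ge(1+\delta)m.$$
This gives $\Lambda(t,(1+\delta)m)\le3\epsilon$, and (16) follows because $\Lambda_c\le\Lambda$.

Starting from $\Lambda_c(m)\le\epsilon$, we can apply (16) more than $\log_3(t_c/\epsilon)$ times. Hence $m<(\epsilon/t_c)^\kappa$, with $\kappa=\log_3(1+\delta)$. In other words $\Lambda_c(m)\ge t_c\,m^{1/\kappa}$ for all $m$, and so
$$M(t,h)\le(h/t_c)^{\kappa/(1+\kappa)}\qquad\text{for all }t<t_c.$$
The probability of a graft between the levels $t$ and $t_c$ is exactly $M(t,\epsilon)$. Thus
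$$\mathbb P_{t_c}(T\ge n)\le S(t)/n+M(t,\epsilon).$$
Taking $\epsilon=n^{-1/25}$ and using (14) and $R\le KT$ completes the proof of (1).

## VII. THE OVERLAP OF TWO AVALANCHES

The dimension enters through the part of a graft that falls inside the existing range. For $t<t_c$ let $G(v)=\mathbb P_t(v\in A)$. We separate the origin by writing
$$G=\delta_0+(\chi-1)g,$$
so that $g$ is a probability distribution with the symmetries of the lattice. Equation (10) gives
$$\partial_tG=(\chi-1)(G*g-J),\qquad J(v)=\sum_a\mathbb P_t(a\in A,\ v\in A)\,g(v-a)\ge0.\tag{17}$$
We define the *overlap* by $\eta=\chi^{-1}\sum_vJ(v)\in[0,1]$.

Hats denote Fourier transforms, and $dk$ is the normalized measure on the torus $[-\pi,\pi]^d$. By Parseval's identity,
$$\eta=\int\hat g\,d\mu,\qquad d\mu=\frac1\chi\,\mathbb E_t\Big|\sum_{a\in A}e^{ik\cdot a}\Big|^2dk.$$
Here $\mu$ is a probability measure, with density at most $\mathbb E_tR^2/\chi$.

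It is convenient to use the variable $u=\ln S$, which runs over $[0,\infty)$ and satisfies $du=\chi\,dt$. Summing (17) over $v$ gives $d\ln(\chi-1)/du=1-\eta$, that is
$$\rho\equiv\frac{(K-1)S}{\chi-1}=\exp\int_0^u\eta\,du'.\tag{18}$$
Put $w=1-\hat g\ge0$ and $b=1-1/\chi\ge1/2$. Then $\hat G/\chi=1-bw$, and the transform of (17) is $\partial_u\hat g=-bw\hat g+\eta\hat g-\hat J/\chi$. Hence
$$|\partial_uw-b\,w(1-w)|\le2\eta.\tag{19}$$

Conversely, $w$ controls $\eta$. Regard (17) as a linear equation for $(\chi-1)g$, with a nonnegative kernel $G$ and a nonpositive source. Duhamel's formula gives $(\chi-1)g\le(K-1)\,g_0*H$, where $g_0$ is the value of $g$ at $t=0$ and $H$ is the convolution exponential of $\int_0^tG\,ds$. Since $\hat H=S\exp(-\int_0^ubw\,du')$, inserting this bound in $J$ yields
$$\eta\le\rho\int|\hat g_0|\,\exp\Big(-\int_0^ubw\,du'\Big)\,d\mu.\tag{20}$$

We now show that **if $\rho$ is bounded, the last two laws in (2) hold.** In that case $S\asymp1/\epsilon$, by (13) and (18). Use (15) with $t=t_c$ and $s=t_c-n^{-1/2}$, together with Markov's inequality. This gives $\mathbb P_{t_c}(X\ge n)\le Cn^{-1/2}$, and so $\mathbb E_t(R\wedge n)\le C\sqrt n$ for $t\le t_c$. For $n=c_1\epsilon^{-2}$ with $c_1$ small we deduce
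$$\mathbb E_t[R;\,R\ge n]\ge\chi/2,\qquad\mathbb P_t(R\ge n)\le C\epsilon.\tag{21}$$
By the Cauchy-Schwarz inequality and (14),
$$\mathbb P_t(R\ge n)\ge\frac{\chi^2}{4\,\mathbb E_tR^2}\ge c\,\epsilon .$$
So $\mathbb P_{t_c}(X\ge n)\asymp n^{-1/2}$.

Above the threshold, (15) with $s=t_c-\epsilon$ and $n\to\infty$ gives $\mathbb P_{t_c+\epsilon}(T=\infty)\le C\epsilon$. For the converse we argue as in [9]. At levels above $t_c$, a range of size at least $n$ receives grafts of size at least $4n$ at rate at least $c\sqrt n$. The mean increase of level needed to make it infinite is then at most $\sum_{j\ge0}(c2^j\sqrt n)^{-1}=2/(c\sqrt n)$. For $n=(4/c\epsilon)^2$, Markov's inequality gives
$$\mathbb P_{t_c+\epsilon}(T=\infty)\ge\tfrac12\,\mathbb P_{t_c}(R\ge n)\ge c'\epsilon .$$

## VIII. THE CASE $d>4$

If the overlap is small, (19) forces the range to spread, and (20) then makes the overlap smaller. We turn this into a continuity argument, with small parameter
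$$\lambda=K\int\hat g_0^{\,4}\,dk.$$
Let $w_0=1-\hat g_0$. We need sets of wave vectors $\Omega_0\supset\Omega_1\supset\cdots$ with three properties:

(i) $w_0\ge1/4$ outside $\Omega_0$.

(ii) If $k\in\Omega_j\setminus\Omega_{j+1}$, then $k+\sigma k\notin\Omega_j$ for some lattice symmetry $\sigma$.

(iii) The normalized volumes satisfy $K|\Omega_j|\le32^{-j}$.

For the range $\ell$ rule with $K\le\ell^d$, take $\Omega_j=\{|k|_\infty<2^{-j}\pi/\ell\}$. We have
$$w_0\ge1-\prod_i\frac{\sin((2\ell+1)k_i/2)}{(2\ell+1)\sin(k_i/2)}.$$
Each factor has modulus at most $1$, and at most $1/2$ if $|k_i|\ge\pi/\ell$. This gives (i). Property (ii) holds with $\sigma$ the identity, since $\ell\ge2$. As $|\Omega_j|=2^{-jd}\ell^{-d}$, property (iii) holds for $d\ge5$. Finally $\lambda\le K\sum_vg_0(v)^2\le K\ell^{-d}$.

For the n.n. rules $\hat g_0=d^{-1}\sum_i\cos k_i$, and we take $\Omega_j=\{w_0<\frac14(\frac47)^j\}$. The average of $w_0(k+\sigma k)$ over all $\sigma$ is $w_0(k)(2-w_0(k))$. On $\Omega_0$ this is at least $\frac74w_0(k)$, which gives (ii). From $w_0\ge2|k|^2/(\pi^2d)$ we get
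$$|\{w_0<s\}|\le\int e^{d(1-w_0/s)/2}dk\le(e\pi s/4)^{d/2}.$$
So $|\Omega_j|\le(4/7)^{(j+1)d/2}$, which gives (iii) for $d\ge13$. Finally $\lambda\le3(2d+1)/(4d^2)$, which tends to zero as $d\to\infty$.

Suppose now that
$$\eta\le10^{-4}\quad\text{and}\quad\rho\le2\qquad\text{for }0\le u\le U.\tag{22}$$
By (14) and (18), the density of $\mu$ is then at most $4Ke^{2u}$. Hölder's inequality in (20) gives a first bound, which uses only $\rho\le2$:
$$\eta\le2\,(4\lambda e^{2u})^{1/4}.\tag{23}$$

For a second bound, put $u_j=4+8j/5$. We claim that
$$w\ge1/20\ \text{ outside }\Omega_j\qquad\text{for }u_j\le u\le U.\tag{24}$$
By (19), $\partial_uw>0$ whenever $w=1/20$. So the inequality $w\ge1/20$ persists once it holds, and (i) settles the case $j=0$.

Assume (24) for $j$. The function $\sqrt{2w(k)}$ is the $L^2(g)$ norm of $1-e^{ik\cdot v}$, so it is subadditive in $k$. By symmetry $w(k+\sigma k)\le4w(k)$. With (ii), this shows that $w\ge1/80$ outside $\Omega_{j+1}$ at $u=u_j$.

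For $u\ge4$ we have $\chi\ge e^u/2>20$, so $b\ge19/20$. As long as $1/80\le w\le1/20$, (19) then gives
$$\partial_uw\ge(19/20)^2w-2\cdot10^{-4}\ge\tfrac78w.$$
Over an interval of length $8/5$ this growth rate gives a factor $e^{7/5}>4$. So $w$ reaches $1/20$ by $u_{j+1}$, and (24) follows by induction.

Given $u\in[4,U]$, choose $j=\lfloor3(u-4)/5\rfloor$, so that $u-u_j\ge(u-4)/25$. Outside $\Omega_j$, the exponential in (20) is at most $e^{-(u-4)/1000}$. On the other hand (iii) gives
$$\mu(\Omega_j)\le4e^{2u}32^{-j}\le128\,e^{2u}\,8^{4-u}.$$
Since $\ln8>2.07$, there is an absolute $C_0$ such that
$$\eta\le C_0\,e^{-u/1000}\qquad\text{for }0\le u\le U.\tag{25}$$

As $\lambda\to0$, the smaller of the bounds (23) and (25) tends to zero, both uniformly on $[0,\infty)$ and in integral. For $\lambda$ below an absolute $\lambda_0\le1$, the hypothesis (22) therefore implies the strict inequalities $\eta<10^{-4}$ and $\rho<2$ on $[0,U]$. These hold at $u=0$ by (23). By continuity they hold for all $u$.

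Thus $\rho$ has a finite limit and $\eta\to0$. Then $d\chi^{-1}/dt=-b(1-\eta)\to-1$, so $\chi\sim1/\epsilon$, and (18) gives $S\sim C/\epsilon$. With Sec. VII this proves (C).

## IX. THE CASE $d\le4$

In low dimension a mean field avalanche does not have enough room. Let $Q=\sum_v|v|^2G(v)$. It is finite below $t_c$, because the range lies within distance $CR$ of the origin. From $\partial_tG\le G*G$ and symmetry we get $Q'\le2\chi Q$. Hence
$$\chi/2\le Q\le CS^2.\tag{26}$$

Take first $d\le3$. The ball of radius $r=(2Q/\chi)^{1/2}\ge1$ carries at least half the mass of $G$, and it contains $n\le Cr^d$ sites. Summing (15) up to $n$, we find
$$\chi(t)/2\le\mathbb E_t(R\wedge n)\le2\chi(s)+Cr^d(t-s)^2S(s).$$
For small $\epsilon$ choose $s=t_c-192\epsilon$. Then $2\chi(s)\le\chi(t)/4$ by (13). Also $S(s)\le S(t)$, and $r^2\le C\epsilon S(t)^2$ by (26). Therefore
$$\epsilon^{-1}\le C\,\epsilon^{2+d/2}\,S^{d+1},$$
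which is the second statement in (3). The exponent of the mean duration is thus at least $7/4$, $4/3$ and $9/8$ for $d=1,2,3$.

Now take $d=4$, and suppose that $\rho$ is bounded, that is $\int_0^\infty\eta\,du<\infty$. Wherever $\hat g<0$, (19) gives $\partial_u|\hat g|\le-|\hat g|/2+2\eta$. So, uniformly in $k$,
$$\hat g\ge-e^{-u/2}-2\int_0^ue^{-(u-u')/2}\eta\,du'=-o(1)\qquad(u\to\infty).$$

Consider the ball $|k|^2\le\chi/(2Q)$. Since $S\asymp1/\epsilon$, its volume is at least $c\epsilon^2$ by (26). On this ball
$$\sum_vG(v)(1-\cos k\cdot v)\le\chi/4,$$
and hence $\hat g\ge1/2$. With $n$ as in (21), we also have there
$$\mathbb E_t\Big[\Big|\sum_{a\in A}e^{ik\cdot a}\Big|;\ R\ge n\Big]\ge\frac\chi2-\frac\chi4=\frac\chi4.$$
By the Cauchy-Schwarz inequality and (21), the density of $\mu$ on the ball is at least
$$\frac{\chi}{16\,\mathbb P_t(R\ge n)}\ge c\,\epsilon^{-2}.$$
So the ball has $\mu$-measure bounded away from zero, and $\eta=\int\hat g\,d\mu\ge c-o(1)$. This contradicts the integrability of $\eta$.

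The increasing function $\rho$ therefore diverges. By (13) and (18), so does $\epsilon S$. This proves (D).

## X. CONCLUSIONS

Using the threshold in place of time as the evolution parameter turns the $L!$ functions of the master equation into $O(L^3)$ ordinary differential equations, with all correlations retained. On the infinite lattice the same evolution yields power law bounds at the threshold for every rule. It also reduces the question of mean field behavior to the integrability of the overlap $\eta$. This fails for $d\le4$, and holds for $d>4$ when the rule is sufficiently spread out.

Two questions remain open. The constants $d_0$ and $1/\lambda_0$ obtained here are very large, and the n.n. rules with $5\le d<d_0$ are not covered. The exponents in (1) are far from optimal, and we have not proved that exact exponents exist for $d\le4$.
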